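\documentclass[11pt]{amsart}
\usepackage{amssymb}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{ex}[thm]{Example}
\numberwithin{equation}{section}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\reg}{reg}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\Tor}{Tor}
\DeclareMathOperator{\st}{st}
\newcommand{\N}{\mathbb{N}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\K}{\mathbb{K}}
\newcommand{\one}{\mathbf{1}}

\begin{document}
\title[The Eisenbud--Goto conjecture for toric ideals]{Fibers and the Eisenbud--Goto conjecture for toric ideals of large degree}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{Toric ideals, fibers, Markov bases, regularity.}
\subjclass[2020]{13D02, 13F65, 14M25}

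\begin{abstract}
We prove the Eisenbud--Goto conjecture for all but finitely many projective toric varieties of each codimension, up to cones. Precisely, a homogeneous toric ideal without linear forms, of codimension $c$ and degree $e\geq e_0(c)$, has regularity at most $e-c+1$. There is no hypothesis on the field, the dimension or the singularities, and the bound is attained for all $c$ and all $e>c$.
\end{abstract}
\maketitle

\section*{Introduction}

Let $\K$ be a field and $R=\K[x_1,\ldots,x_n]$. A lattice $L\subset\Z^n$ whose vectors have coordinate sum zero defines a homogeneous ideal $I_L=(x^u-x^v:\ u-v\in L)$. If $L$ is saturated, then $I_L$ is prime and is called \emph{toric}. The equations of $I_L$ are governed by its \emph{fibers}, the classes of monomials modulo $I_L$. Charalambous, Thoma and Vladoiu \cite{CTV} determined, for any binomial ideal, which fibers carry minimal generators and which carry indispensable binomials. In this paper we determine how large the degree of such a fiber can be for a toric ideal of large degree, and we do the same for all higher syzygies.

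The expected answer is the conjecture of Eisenbud and Goto \cite{EG}: over an algebraically closed field, a homogeneous prime ideal $I$ without linear forms, of codimension $c$ and degree $e$, should satisfy
\[
\reg I\leq e-c+1 .
\]
This holds for Cohen--Macaulay rings \cite{EG} and for curves \cite{GLP}. It is false in general \cite{MP}, and it fails in every fixed codimension $c\geq2$ \cite{Ch}. The toric case was singled out by Sturmfels \cite{St} and has remained open, see \cite{CH}. Peeva and Sturmfels \cite{PS} proved it for $c=2$ by constructing the minimal free resolution. It is also known for simplicial toric varieties under hypotheses on the singularities \cite{HH,Ni,GGG}. For arbitrary toric ideals there are the bounds $\reg I\leq nce$ \cite[Theorem 4.5]{St} and $\reg I\leq e^e(e-1)$ \cite{CH}.

We prove the conjectured inequality for every toric ideal whose degree exceeds a number $e_0(c)$ depending only on the codimension, see Theorem~\ref{main}. Thus each codimension contains at most finitely many toric counterexamples, up to cones. The proof is by contradiction along a sequence and gives no value for $e_0(c)$. The conjecture for $e<e_0(c)$ remains open.

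In Section 1 we recall the simplicial complex of a fiber and collect inequalities for the degree. In Section 2 we show that a fiber which violates the conjecture is long in one distinguished direction. In Section 3 we deduce that the lattice has a circuit of degree $(1-o(1))e$. In Section 4 we show that all points of the configuration then lie in small clusters around the vertices of a pyramid over this circuit. In Section 5 we use this structure to compute exactly, and we derive consequences for Markov bases and sumsets.

Several ingredients are classical. Lemma~\ref{cone} adapts the proximity argument of \cite{CGST}. Factoring out the lattice directions in which a convex body is wide is an idea used in \cite{KL}. The walk in Section 3 is related to Gomory's group relaxation \cite{Go}, and the last step of that section uses the partial sum argument which bounds the Davenport constant.

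\section{Fibers and Degrees of Lattice Ideals}

All lattices $L\subset\Z^n$ have coordinate sum zero, and $L_\RR$ is the real span of $L$. We write $\one_I$ for the indicator vector of $I\subset[n]$, $\one_k$ for a unit vector, and $\deg z=\frac12\|z\|_1$ for $z\in L_\RR$. Let $a_k$ be the class of $\one_k$ in $G=\Z^n/L$, and also its image in $G\otimes\RR$. The coordinate sum induces a degree $|b|$ on $G$.

\begin{defn}
The \emph{fiber} of $b\in G$ is $F_b=\{u\in\N^n:\sum u_ka_k=b\}$. We say that $u$ \emph{contains} $I$ if $u\geq\one_I$. The complex $\Delta_b$ consists of the sets contained in some element of $F_b$.
\end{defn}

By \cite[Theorem 9.2]{MS},
\begin{equation}\label{tor}
\Tor_i^R(R/I_L,\K)_b\cong\widetilde H_{i-1}(\Delta_b;\K).
\end{equation}

If $(a_k)_{k\in\sigma}$ is a basis of $G\otimes\RR$, let $\vol\sigma$ be the index in $G$ of the subgroup it generates. It equals the absolute determinant of the coordinates outside $\sigma$, evaluated on a basis of $L$. With this normalization the degree $\deg L$ of $R/I_L$ is the volume of the convex hull of the $a_k$, also when $G$ has torsion \cite{OPV}.

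A \emph{circuit} of a subspace is a nonzero vector of minimal support. Circuits of a lattice are taken primitive in that lattice. A vector in a subspace of dimension $c$ is a sum of at most $c$ circuits which is \emph{conformal}, that is, has no cancellation in any coordinate.

\begin{lem}\label{deg}
Let $L$ have rank $c$.
\begin{enumerate}
\item[(a)] If the coordinates in $Z\subset[n]$ are independent on $L$ and the projection of $L$ has index $t$ in $\Z^Z$, then $t\cdot\deg\{l\in L:l_Z=0\}\leq\deg L$.
\item[(b)] Replacing two coordinates by their sum does not increase the degree.
\item[(c)] If $l_1,\ldots,l_c$ is a basis of $L$ and $w_1,\ldots,w_c\in[-1,1]^n$, then $|\det(w_i\cdot l_j)|\leq\gamma_c\deg L$, where $\gamma_c$ depends only on $c$.
\end{enumerate}
\end{lem}
\begin{proof}
(a) The $a_k$ with $k\notin Z$ generate a subgroup of index $t$, and their convex hull lies in the original one.

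(b) The new ring is a quotient of $R/(I_L+(x_1-x_2))$. If the rank of the lattice drops, it has the dimension of $R/I_L$. Otherwise its dimension is one less, and $x_1-x_2$ is a nonzerodivisor on $R/I_L\subset\K[G]$, since $a_1-a_2$ has infinite order. In both cases the degree does not increase.

(c) By multilinearity we may assume $w_i\in\{\pm1\}^n$. Add up the coordinates on which $(w_1,\ldots,w_c)$ has the same sign pattern. At most $2^c$ coordinates remain, and by (b) each maximal minor is at most $\deg L$. Apply the Cauchy--Binet formula.
\end{proof}

A circuit $C$ is \emph{empty} if no $a_k$ with $k\notin\supp C$ lies in the convex hull of $\{a_i:i\in\supp C\}$.

\begin{lem}\label{empty}
If $L$ is saturated of rank $c$, the $a_k$ are distinct and $C$ is an empty circuit, then $\deg C\leq\deg L-c+1$.
\end{lem}
\begin{proof}
While points outside $\supp C$ remain, one of them is a vertex of the convex hull. Remove it. If the dimension drops, the configuration was a pyramid and the lattice is unchanged. Otherwise the rank drops by one and the degree by at least one. We end with the lattice $\Z C$, of degree $\deg C$.
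\end{proof}

Our main result is the following.

\begin{thm}\label{main}
For every $c\geq1$ there is an integer $e_0(c)$ such that, over any field and in any number of variables, every homogeneous toric ideal $I$ without linear forms, of codimension $c$ and degree $e\geq e_0(c)$, satisfies
\[
\reg I\leq e-c+1 .
\]
\end{thm}

\begin{ex}\label{curve}
For $e>c$, the projective monomial curve with exponents $0,1,m,m+1,\ldots,e$, where $m=e-c+1$, has codimension $c$ and degree $e$. Index the variables by the exponents. The fiber of $x_1^m$ consists of $x_1^m$ and $x_0^{m-1}x_m$. Their difference is an indispensable binomial of degree $e-c+1$, so Theorem~\ref{main} is sharp.
\end{ex}

\section{Fibers of Large Degree}

Suppose that Theorem~\ref{main} fails for some $c$. By \eqref{tor} there is a sequence of saturated lattices $\widehat L$ of rank $c$, containing no vector $\one_j-\one_k$ with $j\neq k$, of degrees $e\to\infty$, with fibers $F=F_b$ and integers $i_0$ such that $\Delta=\Delta_b$ satisfies
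\begin{equation}\label{hyp}
\widetilde H_{i_0-1}(\Delta)\neq0,\qquad |b|-i_0\geq e-c+1 .
\end{equation}
We fix this sequence until the theorem is proved. The symbols $O$, $o$, $\gtrsim$, $\asymp$ and the word \emph{bounded} refer to it; the number of variables need not be bounded. We pass to subsequences freely, and assertions are meant for all sufficiently late terms. A property proved for an arbitrary sequence of choices holds uniformly in those choices.

Delete the coordinates which vanish on all of $F$, and let $L\subset\Z^n$ consist of the vectors of $\widehat L$ which vanish on them. Then $L$ has rank at most $c$ and degree at most $e$, and $F$ is a fiber of $L$. Let $P$ be the polytope of nonnegative points of $F+L_\RR$, and let $r_k\geq1$ be the maximum of the $k$-th coordinate on $P$. Since $\dim P\leq c$, the centroid $y^*$ of $P$ satisfies $y^*_k\geq r_k/(c+1)$. Hence, for the norm
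\[
\|z\|_r=\max_k|z_k|/r_k
\]
on $L_\RR$, the polytope $P$ has diameter at most $1$ and contains the ball of radius $1/(c+1)$ about $y^*$.

We may assume that each successive minimum of $L$ for this norm either tends to $0$ or is $\gtrsim1$. Let $U$ be the span of vectors realizing the minima of the first kind, and $L_0=L\cap U$. Every point of $U$ is within $\|\cdot\|_r$-distance $o(1)$ of $L_0$. Also $r_k\to\infty$, uniformly over the coordinates $k$ which do not vanish on $U$.

Let $\alpha\leq\nu$ be the quotient norms of $\|\cdot\|_r$ and $\|\cdot\|_1$ on $L_\RR/U$. Nonzero elements of $L/L_0$ have $\alpha\gtrsim1$. Let $\kappa$ be the largest $\ell_1$-norm of a circuit of $L_0$, and $\mu_j$ the largest absolute $j$-th entry of such a circuit; if $L_0=0$ put $\kappa=1$ and $\mu_j=0$.

In a compact set of vectors, a basis of the span with maximal determinant expresses every member with coefficients in $[-1,1]$. This has two consequences. First, $\sum\mu_j\leq c\kappa$. Second, if $\nu\leq\delta$ on a compact set $Q\subset L_\RR/U$, there are numbers $\zeta_j$ such that
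\begin{equation}\label{lift}
\textstyle\sum\zeta_j\leq c\delta,\ \text{ and each element of $Q$ has a lift $z$ with }|z_j|\leq\zeta_j\text{ for all }j.
\end{equation}

\begin{lem}\label{cone}
Let $x\in F$, $y\in P$ and $y-x-z\in U$. If $y_j>|z_j|+c(\|z\|_1+2)\mu_j$, then some element of $F\cap(x+U)$ contains $\supp x\cup\{j\}$.
\end{lem}
\begin{proof}
Write $y-z-x=\sum\lambda_sC^s$ conformally, with at most $c$ circuits $C^s$ of $L_0$ and $\lambda_s>0$. Put $t=\|z\|_1+1$ and $x'=x+\sum\lfloor\max(\lambda_s-t,0)\rfloor C^s$. If $x'_k<x_k$, then $x'_k\geq y_k-z_k+t\geq1$. Moreover $x'_j\geq y_j-|z_j|-c(t+1)\mu_j>0$.
\end{proof}

\begin{prop}\label{omega}
We have $\kappa=o(e)$. There is a linear form $\omega$ on $L_\RR/U$, whose range on $P$ has length $1$, such that $|\omega|=O(\alpha)$, $|\omega|=o(\nu)$, and $\nu=O(\alpha)$ on $\ker\omega$.
\end{prop}
\begin{proof}
By \eqref{hyp}, $\Delta$ is not a cone. Let $\delta$ be the $\nu$-diameter of $P$.

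Suppose $\kappa(\delta+1)=o(e)$. Apply \eqref{lift} to $P-P$. The numbers $\zeta_j+c(c\delta+2)\mu_j$ have sum $o(e)$, so a fixed $y\in P$ exceeds this number in some coordinate $j$. By Lemma~\ref{cone}, $\Delta$ is a cone with apex $j$, a contradiction.

Suppose $\delta$ is bounded. By the previous case $U\neq0$. For $x\in F$ we have $y^*-z\in x+U$ with $\|z\|_1\leq\delta$. Round this point to $x+L_0$. The coordinates which do not vanish on $U$ become positive, and the others are those of $x$. Again $\Delta$ is a cone. We conclude that $\delta\to\infty$ and $\kappa\delta\gtrsim e$.

Approximate $\alpha$ and $\nu$ by Euclidean norms and diagonalize these simultaneously. This gives coordinates $t_1,\ldots,t_m$ on $L_\RR/U$ and numbers $s_1\geq\cdots\geq s_m\gtrsim1$ with $\alpha\asymp\max|t_i|$ and $\nu\asymp\max s_i|t_i|$. Then $s_1\asymp\delta$. By Minkowski's theorem, $L/L_0$ has covolume $\gtrsim1$ in these coordinates. By the Hahn--Banach theorem, the forms $s_it_i$ are given on $L_\RR$ by vectors with bounded entries.

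If $U\neq0$, take also the sign vector of a longest circuit of $L_0$, and $\dim U-1$ coordinates which vanish on that circuit and are independent on $U$. Their determinant on $L_0$ is a nonzero multiple of $\kappa$. Lemma~\ref{deg}(c) now gives $\kappa s_1\cdots s_m=O(e)$. Hence $\kappa=o(e)$ and $s_2,\ldots,s_m$ are bounded. Take for $\omega$ the appropriate multiple of $t_1$.
\end{proof}

The \emph{level} of a point of $F+L_\RR$ is the affine function with linear part $\omega$ which maps $P$ onto $[0,1]$. From now on $\zeta_j$ is given by \eqref{lift} for $Q=\{\omega=0,\ \alpha\leq1\}$, and $\theta_j=\zeta_j+c(\sum_k\zeta_k+2)\mu_j$. Then
\[
\textstyle\sum\zeta_j=O(1),\qquad\sum\theta_j=o(e).
\]
Lemma~\ref{cone} applies whenever $x$ and $y$ have the same level and $y_j>\theta_j$. Let $y^0,y^1\in P$ be \emph{any} points of levels $0$ and $1$. The segment between them meets all levels and $\Delta$ is not a cone, so $\min(y^0_j,y^1_j)\leq\theta_j$ for all $j$. Therefore
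\begin{equation}\label{disjoint}
\textstyle\sum_j\min(y^0_j,y^1_j)=o(e).
\end{equation}
A \emph{middle} level is one which stays in a fixed compact subset of $(0,1)$.

\begin{lem}\label{pair}
There is a face $I^\circ\in\Delta$ contained in elements $u^\circ,v^\circ\in F$ of levels $o(1)$ and $1-o(1)$, and in no element of $F$ of middle level.
\end{lem}
\begin{proof}
Choose $\eta\to0$ with $\sum\theta_j<\eta|b|$. Let $\Delta_0$, $\Delta_1$, $\Delta'$ be generated by the supports of the elements of $F$ with level in $[0,1-\eta]$, $[\eta,1]$, $[\eta,1-\eta]$ respectively. Some $j$ has $\eta y^0_j>\theta_j$. Lemma~\ref{cone}, applied with $y\in[y^0,y^1]$, shows that $\Delta_0$ and $\Delta'$ are void or cones with apex $j$. Likewise $\Delta_1$ is void or a cone. Since $\Delta=\Delta_0\cup\Delta_1$ is not acyclic, the Mayer--Vietoris sequence gives a face $I^\circ\in(\Delta_0\cap\Delta_1)\setminus\Delta'$.
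\end{proof}

Put $c_0=1/(10(c+1))$. Only boundedly many $k$ have $\zeta_k>c_0$, and we may assume that for each of them $r_k$ is bounded or tends to infinity.

\begin{defn}
A coordinate $k$ is \emph{light} if $\zeta_k>c_0$ and $r_k$ is bounded. We write $\Lambda$ for the set of light coordinates. They vanish on $U$.
\end{defn}

The next two lemmas show that only the light coordinates matter at middle levels.

\begin{lem}\label{bounded}
No $z\in L_\RR$ satisfies $\alpha(z)=2$, $|\omega(z)|\leq\frac1{4(c+1)}$ and $(y^*+z)_\Lambda\geq0$.
\end{lem}
\begin{proof}
Modulo $U$ we may write $z=\omega(z)(y^1-y^0)+z'$ with $|z'_k|\leq3\zeta_k$. For $k\notin\Lambda$ we have $\zeta_k\leq c_0r_k$, so $y^*_k+z_k\geq\frac{3r_k}{4(c+1)}-3c_0r_k>0$. Thus $y^*+z\in P$ and $\alpha(z)\leq1$.
\end{proof}

\begin{lem}\label{middle}
Let $x\in F+L$ have middle level and let $I\subset[n]$. Assume that either
\begin{enumerate}
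\item[(a)] $x\in F$ and $x$ contains $I$, or
\item[(b)] $(x-\one_I)_\Lambda\geq0$, and $I$ is contained in elements $u,v\in F$ of levels $o(1)$ and $1-o(1)$.
\end{enumerate}
Then some $x'\in F$ of the same level contains $I$. We may also require $x'_k>0$ for boundedly many prescribed $k$ with $r_k\to\infty$.
\end{lem}
\begin{proof}
We have $\alpha(x-y^*)<8(c+1)$, since otherwise $2(x-y^*)/\alpha(x-y^*)$ contradicts Lemma~\ref{bounded}. A convex combination $y'$ of $y^0,y^1,y^*$ has the level of $x$ and satisfies $y'_k\gtrsim r_k$. So $x+U$ has a point $y'+z$ with $\|z\|_1=O(1)$. Round it to $x'\in x+L_0$.

Let $N\to\infty$ sufficiently slowly. If $r_k\geq N$, then $x'_k\geq1$. If $r_k<N$, then $x'_k=x_k$, and either $k\in\Lambda$ or $\zeta_k\leq c_0$. Only the last possibility, in case (b), needs an argument. Let $y\in[u,v]$ have the level of $x$. Then $\alpha(x-y)\leq9(c+1)$, so $|x_k-y_k|\leq9(c+1)c_0<1$. As $y\geq\one_I$ and $x_k$ is an integer, $x_k\geq(\one_I)_k$.
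\end{proof}

\section{Circuits of Nearly Maximal Degree}

Fix points $y^0,y^1\in P$ of levels $0$ and $1$ at minimal $\ell_1$-distance. The aim of this section is the following statement.

\begin{thm}\label{circuit}
There are a circuit $C$ of $L$, a set $Z=B\sqcup Z'$ with $Z'\subset\Lambda$, and $z^*\in L_\RR$ such that:
\begin{enumerate}
\item[(a)] $\deg C=(1-o(1))e$ and $\omega(C)=1+o(1)$, and the projection $L\to\Z^Z$ is onto with kernel $\Z C$;
\item[(b)] for $k\in B$, some vector of $L_0$ of degree $o(e)$ projects to $\one_k$;
\item[(c)] $\omega(z^*)=1$, $z^*_B=0$, $z^*_{Z'}$ is bounded, $y^0+z^*/c\geq0$ and $y^1-z^*/c\geq0$;
\item[(d)] no $l\in L$ with $l_k\geq\min(0,C_k)$ for all $k\in\Lambda$ has $\omega(l)$ at a middle level.
\end{enumerate}
\end{thm}

Decompose $y^1-y^0$ conformally into at most $c$ circuits $z^s$ of the space $U+\RR(y^1-y^0)$. Since $y^0+z^s\in P$, minimality of the distance gives $\omega(z^s)>0$. By \eqref{disjoint}, one of the vectors $z^s/\omega(z^s)$ has degree at least $(1-o(1))e$. Let $z^*$ be any such vector. It is congruent to $y^1-y^0$ modulo $U$, so $z^*_\Lambda$ is bounded.

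No nonzero vector of $U$ is supported in $\supp z^*$. Hence some set $B$ of coordinates vanishing on $z^*$ is a basis of the dual of $U$. Let $W=\{z\in L_\RR:z_B=0\}$, a complement of $U$. The basis of $U$ dual to $B$ consists of circuits of $L_0$ divided by nonzero integers. So $\|z\|_1\leq(1+\kappa)\nu(z)$ on $W$, and Proposition~\ref{omega} gives
\begin{equation}\label{W}
\|z-\omega(z)z^*\|_1=o(e)\,\alpha(z)\qquad(z\in W).
\end{equation}

Let $\pi(z)$ be the sum of the $z_k$ with $k\notin\Lambda$ and $z^*_k>0$, and put $M=\pi(z^*)=\deg z^*-O(1)$. Then $\pi/M=\omega+o(\alpha)$ on $W$. Rescaling to $\alpha=2$ and using Lemma~\ref{bounded}, we obtain for $z\in W$:
\begin{enumerate}
\item[(B1)] if $\pi(z)=O(M)$ and $z_\Lambda$ is bounded below, then $\alpha(z)$ and $z_\Lambda$ are bounded;
\item[(B2)] if $\pi(z)=o(M)$ and $z_\Lambda\geq-o(1)$, then $\alpha(z)$ and $z_\Lambda$ are $o(1)$.
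\end{enumerate}

Send $z\in W$ to $(z_\Lambda,z_+,z_-)$, where $z_+=\pi(z)$ and $z_-$ is the sum of the remaining coordinates. This map is injective by (B2). It identifies $L\cap W$ with a lattice $\overline L$ in boundedly many coordinates, of degree $\bar e\leq e$ by Lemma~\ref{deg}. Until the end of this section, $G$ and the points $a_k,a_+,a_-$ are those of $\overline L$.

Call $l\in\overline L$ \emph{admissible} if $(u^\circ-\one_{I^\circ}+l)_\Lambda\geq0$. By (B1) and Lemmas~\ref{pair} and~\ref{middle}, there is $\varepsilon\to0$, $\varepsilon>0$, such that
\begin{equation}\label{gap}
\text{no admissible $l$ has }\varepsilon M\leq\pi(l)\leq(1-\varepsilon)M.
\end{equation}
Choose an admissible $l^\circ$ maximizing $\pi$ subject to $\pi(l^\circ)<\varepsilon M$. Then $\pi(l^\circ)\geq0$, and $w=(u^\circ-\one_{I^\circ}+l^\circ)_\Lambda$ is bounded.

\begin{prop}\label{walk}
We have $M=(1+o(1))e$, and there is $g\in\overline L$ with $w+g_\Lambda\geq0$ and $\pi(g)=(1+o(1))e$. There is a basis $\sigma=\{+\}\cup\tau$, $\tau\subset\Lambda$, with $\vol\sigma=(1-o(1))e$. Each $k\in\Lambda$ has some $\beta(k)\in\tau$ with $a_k=a_{\beta(k)}+o(1)$ in the coordinates of this basis.
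\end{prop}
\begin{proof}
\emph{States.} Let $X$ run over the facets not containing $a_+$ of the cone spanned by the points. Let $h_X$ be the linear form vanishing on $X$ with $h_X(a_+)=1$. Triangulate each $X$ using points of the configuration, and join the simplices to $a_+$. The resulting simplices $\sigma$ dissect the convex hull. If $n_X$ is the total volume of those over $X$, then
\begin{equation}\label{pyr}
\textstyle\sum_Xn_X=\bar e,\qquad\sum_Xn_Xh_X(a_k)\leq\bar e\quad(k\in\Lambda).
\end{equation}
The second sum is the volume of the non-overlapping pyramids with apex $a_k$.

Let $\Pi$ be the union of the parallelepipeds $\Pi_\sigma=\sum_{k\in\sigma}(0,1)a_k$. For generic $\xi\in G\otimes\RR$, a \emph{state} is an element $s\in G$ with $\xi+s\in\Pi$. Exactly $n_X$ states lie over $X$.

We assign to each state over $X$ an \emph{input} $k\in\Lambda\cup\{-\}$ with $h_X(a_k)>0$, using each $k\in\Lambda$ at most $w_k$ times. If $a_-\notin X$, take the input $-$. For the other facets, let $z\in W$ be congruent to $v^\circ-u^\circ-l^\circ$ modulo $U$. Then $w+z_\Lambda\geq0$ and $z_+\geq(1-o(1))\bar e$. If $a_-\in X$, the relation $z$ gives $\sum_kw_kh_X(a_k)\geq z_+$. For a family $\mathcal X$ of such facets, let $J$ be the set of light $k$ with $h_X(a_k)>0$ for some $X\in\mathcal X$. By \eqref{pyr},
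\[
z_+\sum_{X\in\mathcal X}n_X\leq\bar e\sum_{k\in J}w_k .
\]
Both sums are integers and $w$ is bounded, so $\sum_{\mathcal X}n_X\leq\sum_Jw_k$. Hall's theorem gives the assignment. In particular, the simplices containing $a_-$ have bounded total volume.

\emph{A long cycle.} If $s$ has input $k$, take integer parts in the simplicial cone containing $\xi+s+a_k$. This writes $s+a_k$ as a new state plus a sum of points of the configuration, the \emph{outputs} of the step. The function $\min_Xh_X$ equals the $a_+$-coordinate on each cone, and at $\xi+s$ the minimum is attained by one facet only. So it increases strictly when the input is added. When the outputs are removed, it decreases by the number of outputs $a_+$.

This map on states has a cycle. Its outputs minus its inputs form a vector $g\in\overline L$ with $w+g_\Lambda\geq0$ and $\pi(g)\geq1$. Since $g$ has coordinate sum zero, $\pi(g)$ is at most the length of the cycle. By \eqref{gap} and the choice of $l^\circ$,
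\[
(1-2\varepsilon)M\leq\pi(g)\leq\text{length}\leq\bar e\leq e\leq(1+o(1))M .
\]
This proves the first assertion, and shows that all but $o(e)$ states lie on the cycle. By (B1), only boundedly many steps of the cycle have a light input or output; call them \emph{events}. The number of outputs $a_-$ and the degrees of the points of $\Pi$ are bounded as well. Hence an arc of $t$ steps has $t+O(1)$ outputs $a_+$.

\emph{Translates of $\Pi$.} Let $\emptyset\neq J\subset\Lambda$ and $a_J=\sum_{k\in J}a_k$. Suppose that $s$ and $s+a_J$ lie on the cycle. Take the outputs minus the inputs of the arc from $s$ to $s+a_J$, and add $\one_J$. We get $l\in\overline L$ with $l^\circ+l$ admissible. By \eqref{gap}, one of the two arcs between these states has length $o(e)$. It contains an event, for otherwise it yields a vector with light part $\one_J$ and $\pi=o(M)$, against (B2). So only $o(e)$ states $s$ are such that $s+a_J$ is a state. Normalize Lebesgue measure so that $\Pi_\sigma$ has measure $\vol\sigma$. Averaging over $\xi$ gives
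\begin{equation}\label{overlap}
\text{the measure of }\Pi\cap(\Pi-a_J)\text{ is }o(e).
\end{equation}

There are boundedly many simplices. Suppose that two of them, $\sigma$ and $\sigma'$, have volume $\gtrsim e$. Neither contains $a_-$, and by Cramer's rule all points have bounded coordinates in the basis $\sigma'$. For a small constant $t>0$, a generic $y\in t\Pi_\sigma$ therefore has $\sigma'$-coordinates in $(-1,1)$. The set $J$ of its negative coordinates is nonempty, and does not contain $+$ because $h_X(y)>0$ for all $X$. As $y+a_J\in\Pi_{\sigma'}$, this contradicts \eqref{overlap}. So one simplex $\sigma=\{+\}\cup\tau$ has volume $(1-o(1))e$.

Let $k\in\Lambda$. A negative $\sigma$-coordinate $-t$ of $a_k$ gives a simplex of volume $t\vol\sigma$ outside $\sigma$, so $t=o(1)$. By \eqref{overlap} with $J=\{k\}$, some coordinate of $a_k$ is $1+o(1)$, and then the others are $o(1)$. By (B2) the large one is not the $a_+$-coordinate.
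\end{proof}

\begin{proof}[Proof of Theorem~\ref{circuit}]
Proposition~\ref{walk} holds for each permitted choice of $z^*$, so all $z^s/\omega(z^s)$ have degree at most $(1+o(1))e$. The average of these degrees with weights $\omega(z^s)$ is at least $(1-o(1))e$. We may therefore take $z^*$ from a term with $\omega(z^s)\geq1/c$. Put $Z'=\Lambda\setminus\tau$. Then (c) holds.

Let $C$ be the circuit of $\overline L$ supported in $\sigma\cup\{-\}$ with $C_-<0$. Then $|C_-|=\vol\sigma/\iota$, where $\iota$ is the index of the projection of $\overline L$ in $\Z^{Z'}$. For a vector $z$, let $\tilde z\in\RR^\tau$ record the sums of $z_\Lambda$ over the classes $\beta^{-1}(j)$. If $z\in W$ and $z_{Z'}$ is bounded, Proposition~\ref{walk} gives
\begin{equation}\label{tilde}
\tilde z=(z_-/C_-)\,C_\tau+o(1).
\end{equation}
In particular the bounded integer vector $\tilde g$ equals $\iota C_\tau$. We claim that $\iota=1$, and that some admissible $l'$ with $\pi(l')=o(e)$ satisfies
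\begin{equation}\label{supply}
(u^\circ-\one_{I^\circ}+l')_k\geq-\min(0,C_k)\qquad(k\in\Lambda).
\end{equation}
If $C_\tau=0$, all multiples of $C$ are admissible, so the claim follows from \eqref{gap}.

Otherwise $\iota$ and $C_\tau$ are bounded. Write $\tilde g=t\gamma$ with $\gamma\in\Z^\tau$ primitive and $t\geq1$, and let $K=\{z\in\Z^\Lambda:\tilde z\in\Z\gamma\}$. The lattice $\overline L$ is generated by $C$ and vectors $z$ with bounded $z_{Z'}$ and $0\leq z_-/C_-<1$. By \eqref{tilde} its projection $K'$ to $\Z^\Lambda$ lies in $K$. The index is $\iota\gcd(C_\tau)=t$. Also by \eqref{tilde}, a bounded $z\in K'$ with $\tilde z=j\gamma$ comes from a vector with $\pi=(j/t+o(1))M$.

Split $g_\Lambda$ conformally into $t$ integer vectors, each with class sums $\gamma$. For any ordering of them, \eqref{gap} shows that the partial sums $p_0,\ldots,p_{t-1}$ are distinct modulo $K'$. So they exhaust $K/K'$, and so do $p_1,\ldots,p_t$.

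Let $\beta(k)=\beta(k')$ and $g_{k'}\neq0$. If $g_{k'}<0$, put last a summand involving $k'$. Some $p_j+\one_k-\one_{k'}$ with $0\leq j<t$ lies in $K'$. It is at least $-w$, so $j=0$ by \eqref{gap}. If $g_{k'}>0$, put such a summand first and use $0<j\leq t$; now $j=t$. In both cases $\one_k-\one_{k'}\in K'$. Hence each summand is congruent to $\gamma$, which therefore has order $t$ in $K/K'$. This order is also $\gcd(C_\tau)$, so $\iota=1$. Finally $\tilde w\geq-\tilde g=-C_\tau$. Adding to $l^\circ$ boundedly many of the exchanges just found gives \eqref{supply}.

View $C$ in $L$. It generates $\{l\in L:l_Z=0\}$, has $\omega(C)=1+o(1)$, and by \eqref{W} has degree $(1+o(1))e$. Lemma~\ref{deg}(a) now gives (a). If $l$ violated (d), then Lemma~\ref{middle}(b) applied to $u^\circ+l'+l$ would contradict Lemma~\ref{pair}.

For $k\in B$, let $z\in U$ have $z_B=\one_k$. Then $\|z\|_1\leq\kappa$ and $z_\Lambda=0$. By (a), $z+\theta C\in L$ for some real $\theta$. If $\theta\notin\Z$, some multiple $j\theta$ has fractional part $\theta'\in[\frac14,\frac34]$, and $jz+\theta'C$ violates (d). So $z\in L_0$, which is (b).
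\end{proof}

\section{Clusters}

The points $a_k$ are now again those of $L$. Put $E=\deg C$, $S=\{i:C_i<0\}$ and $T=\{j:C_j>0\}$. The indices outside $Z\cup S\cup T$ are called \emph{apexes}, since the points outside $Z$ form an iterated pyramid over the circuit.

\begin{lem}\label{model}
For $k\in Z$ there is $l^k\in L$ of the form
\[
l^k=\one_k-f^k+\phi_kC,\qquad|\phi_k|\leq\tfrac12,
\]
where the real vector $f^k$ vanishes on $Z$, has sum $1$, and has negative entries of total size $o(1)$.
\end{lem}
\begin{proof}
Take a vector of $L$ projecting to $\one_k\in\Z^Z$ and write it as $\one_k-f+\phi C$. Choose the real number $\phi$ so that the total size $N$ of the negative entries of $f$ is minimal. Changing the vector by a multiple of $C$ gives $|\phi|\leq\frac12$.

We have $a_k=\sum f_ia_i$. Adding $a_k$ to the pyramid increases the volume by at most $e-E=\delta E$, where $\delta=o(1)$. At an apex, $f_i$ is an integer, and a negative value would add volume at least $E$. For $i\in S$ and $j\in T$, the facet omitting $i$ and $j$ contributes $\max(0,-C_jf_i-|C_i|f_j)$. So these numbers have sum at most $\delta E$.

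Let $S'=\{i\in S:f_i<0\}$, $T'=\{j\in T:f_j\leq0\}$, $N_S=\sum_{S'}|f_i|$ and $\lambda=\sum_{S'}|C_i|/E$. Summing over $S'\times T$ gives $N_S\leq\delta+\lambda(1+N)$. Minimality of $N$ gives $\sum_{T'}C_j\geq\lambda E$, so summing over $S'\times T'$ gives $\lambda N_S\leq\delta$. Hence $N_S^2\leq\delta(1+2N)$. The same holds on $T$, and $N=o(1)$ follows.
\end{proof}

The $l^k$ and $C$ form a basis of $L$. We call $\phi_k$ the \emph{offset} of $k$, and put $l^k=0$, $\phi_k=0$ for $k\notin Z$. We may assume that each index is \emph{near}, meaning $\phi_k\to0$, or \emph{far}, meaning $|\phi_k|\gtrsim1$.

For $k\in B$ the vector in Theorem~\ref{circuit}(b) is $l^k$, so $k$ is near and $l^k\in U$. Thus far indices are light. Since $|\omega|=o(\nu)$, we have $\omega(l^k)=\phi_k+o(1)$. For the same reason
\begin{equation}\label{zstar}
\textstyle z^*=(1+o(1))C+\sum_{k\in Z'}z^*_k(\one_k-f^k).
\end{equation}
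By Theorem~\ref{circuit}(c), once $|C_i|$ or $C_j$ exceeds a suitable constant,
\begin{equation}\label{ends}
y^0_i\geq|C_i|/2c\quad(i\in S),\qquad y^1_j\geq C_j/2c\quad(j\in T).
\end{equation}
Each statement below has a mirror image, obtained by exchanging $y^0$ with $y^1$ and replacing $C,\omega,\phi_k$ by their negatives. We use both.

\begin{lem}\label{nomove}
Let $l\in L$ satisfy $\|l-\phi C\|_1=O(1)$, where $0<\phi\to0$. Suppose $l_j\geq1$ and $\phi C_j\geq\frac12$ for some $j\in T$. Then there is no constant $t>0$ with $y^0+tl/\phi\geq0$.
\end{lem}
\begin{proof}
Otherwise $y=y^0+tl/\phi\in P$. Light coordinates are bounded on $P$, so $l_\Lambda=0$. Thus $l$ is a bounded combination of the $l^k$, $k\in B$, plus an integer multiple of $C$. This multiple is zero because $\deg l=o(e)$. So $l\in U$ and $y$ has level $0$.

If $\phi E\to\infty$, then $\|l/\phi-C\|_1=o(e)$, and by \eqref{zstar} both $y$ and $y^1$ dominate a constant multiple of $C$ on $T$, up to an error $o(e)$. If $\phi E$ is bounded, then $y_j\gtrsim e$ and $y^1_j\gtrsim C_j\gtrsim e$. Both cases contradict \eqref{disjoint}.
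\end{proof}

\begin{prop}\label{cluster}
For every $k\in Z$ there is $\beta\notin Z$ with $\|f^k-\one_\beta\|_1=o(1)$ and $\phi_kC_\beta=o(1)$.
\end{prop}
\begin{proof}
This is clear if $f^k$ is nonzero at an apex, so assume that $f^k$ is supported in $S\cup T$.

Suppose that $k$ is far. Add a multiple of $C$ to $l^k$ to obtain $l$ with offset $\phi$ at a middle level. For $i\in S\cup T$ we have $l_i=\phi C_i-f^k_i>\min(0,C_i)-1$. As $l$ is integral, it violates Theorem~\ref{circuit}(d).

So $k$ is near. We have $\phi_k\neq0$, since otherwise $l^k=\one_k-\one_\beta$. By symmetry let $\phi=\phi_k>0$, and put $l=l^k$. Suppose that some $\beta$ has $l_\beta<0$ and $\phi C_\beta=o(1)$. Then $f^k_\beta\geq1-o(1)$ and we are done. Note that for $\beta\in T$ the condition $l_\beta<0$ already forces $\phi C_\beta=o(1)$.

In the remaining case, every $i$ with $l_i<0$ lies in $S$ and has $\phi|C_i|\gtrsim1$, so $|l_i|=O(\phi|C_i|)$. By \eqref{ends}, $y^0+tl/\phi\geq0$ for some constant $t>0$. The entries of $l$ on $S$ are nonpositive and $l$ is not of the form $\one_k-\one_i$, so $l_j\geq1$ for some $j\in T$. Then $\phi C_j=l_j+f^k_j\geq\frac12$, contradicting Lemma~\ref{nomove}.
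\end{proof}

\begin{defn}
The \emph{cluster} of an index $\beta\notin Z$ consists of $\beta$, its \emph{base}, and the $k\in Z$ attached to $\beta$ by Proposition~\ref{cluster}. A cluster is \emph{wide} if it has a far member, and \emph{narrow} otherwise. An index is \emph{single} if it is alone in its cluster. We write $\bar x_\beta$ for the sum of the entries of $x$ on the cluster of $\beta$.
\end{defn}

The base of a wide cluster is an apex. If $\beta$ is an apex, $\bar x_\beta$ is constant on $P$.

\begin{ex}
For the curve of Example~\ref{curve}, let $C$ be the circuit on the exponents $0,1,m$. The clusters are $\{0\}$, $\{1\}$ and $\{m,\ldots,e\}$, and all are narrow.
\end{ex}

For distinct $k,k'$ in one cluster, put $\phi=\phi_{k'}-\phi_k$. Then
\begin{equation}\label{move}
l^{k'}-l^k=\one_{k'}-\one_k+m,\qquad m_i=(1+o(1))\phi C_i+o(1),
\end{equation}
uniformly in $i$, where the integer vector $m$ is supported in $S\cup T$. We call $l^{k'}-l^k$ a \emph{move} of offset $\phi$, and write $m^k$ for the vector $m$ of $l^k$. By integrality, either $m_i=0$ and $\phi C_i=o(1)$, or $|\phi C_i|\geq1-o(1)$ and $m_i=(1+o(1))\phi C_i$. In particular $m$ vanishes at the base of its own cluster.

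The vector $m$ is nonzero and has sum zero, so it is nonzero on both $S$ and $T$. Fix $p\in T$ and $q\in S$ with $C_p$ and $|C_q|$ maximal. Then every move has
\begin{equation}\label{pq}
m_p=(1+o(1))\phi C_p\neq0,\qquad m_q=(1+o(1))\phi C_q\neq0 .
\end{equation}
Consequently $p$ and $q$ are single, and the offsets in a cluster are distinct.

We may replace the base $\beta$ of a cluster by any near member $k$. This replaces $C$ by $C+C_\beta l^k$, and $m$ by $m+m_\beta l^k$ in each move. For $i\neq\beta$ we have $C_\beta m^k_i=o(|C_i|)$ and $m_\beta m^k_i=o(|\phi C_i|)$, because $\phi_kC_\beta=o(1)$. So the entry of $C$ in each cluster changes by a factor $1+o(1)$, and \eqref{move} and \eqref{pq} persist with the same differences of offsets. A choice of near bases is called a \emph{frame}. In each frame, $S,T,C,l^k,m^k$ have the corresponding meaning, and offsets are measured from the base. The \emph{bottom frame} uses the near member of largest offset in every cluster, and the \emph{top frame} the near member of smallest offset.

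Define a linear form $h$ on $L_\RR$, in the original frame, by $h(C)=1$, $h(l^k)=0$ for near $k$, and $h(l^k)=\phi_k$ for far $k$. These values are the same in all frames. If $h(z)$ and $z_\Lambda$ are bounded, then $h(z)=\omega(z)+o(1)$.

\begin{prop}\label{pool}
Let $x\in P$.
\begin{enumerate}
\item[(a)] We have $x_p>0$ or $x_q>0$.
\item[(b)] If $x$ has level $o(1)$, then $\bar x_i\geq|C_i|/3c$ for all $i\in S$. If $x$ has level $1-o(1)$, then $\bar x_j\geq C_j/3c$ for all $j\in T$.
\item[(c)] If $x\in F$ has middle level, then $\supp x\cup\{p,q\}\in\Delta$.
\end{enumerate}
\end{prop}
\begin{proof}
In the bottom frame put $\Phi(x)=\sum_{k\text{ near}}x_k|\phi_k|$. We claim that $\Phi(y^0)=o(1)$. Otherwise $y^0_k|\phi_k|\gtrsim1$ for some near $k$. Consider, in the original frame, the move from $k$ to the bottom base of its cluster. Its offset is $\phi=|\phi_k|$. Its negative entries are $-1$ at $k$, and entries $O(\phi|C_i|)$ at indices $i\in S$ with $|C_i|\to\infty$. By \eqref{ends} it contradicts Lemma~\ref{nomove}, with $j=p$.

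Let $t$ be the level of $x$. Expand $x-y^0$ in the bottom frame. Since far coordinates are bounded, we find for $i\in S\cup T$ that
\begin{equation}\label{expand}
\textstyle\bar x_i=\bar y^0_i+tC_i+\sum_{k\text{ near}}x_km^k_i+o(|C_i|).
\end{equation}

In the original frame a move satisfies $\|m-\phi C\|_1=o(1)$ and $|\phi|E\geq1-o(1)$. So the $j\in T$ at which some move has $m_j=0$ satisfy $\sum C_j=o(e)$. By \eqref{disjoint} and \eqref{zstar}, $\sum_T\min(y^0_j,C_j)=o(e)$. Hence some $j\in T$ has $y^0_j=o(C_j)$ and $m_j\neq0$ for all moves; it is single. For this $j$, \eqref{expand} reads $0\leq x_j/C_j=t-(1+o(1))\Phi(x)+o(1)$. Therefore
\[
\Phi(x)\leq t+o(1).
\]

By \eqref{zstar} and Theorem~\ref{circuit}(c), $\bar y^0_i\geq|C_i|/2c$ for every $i\in S$. Now \eqref{expand} and its mirror image give (b). Together with \eqref{pq} it gives $x_p/C_p+x_q/|C_q|\geq1/2c-o(1)$, which is (a).

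If some near index is not a base, then $C_p,|C_q|\to\infty$ by \eqref{pq}. So $r_p,r_q\to\infty$, and (c) follows from Lemma~\ref{middle}(a). Otherwise \eqref{expand} gives $x_p>0$ at a middle level, and its mirror image gives $x_q>0$.
\end{proof}

\section{Regularity of Toric Ideals}

For a set $J$ let $\st(J)=\{I:I\cup J\in\Delta\}$. By Proposition~\ref{pool}(a), $\Delta=\st(p)\cup\st(q)$.

\begin{defn}
A face $I$ is \emph{critical} if it lies in $\st(p)\cap\st(q)$ but not in $\st(\{p,q\})$.
\end{defn}

A critical face contains neither $p$ nor $q$. The three stars are cones or void. So \eqref{hyp} and the Mayer--Vietoris sequence show that the relative chain complex spanned by the critical faces has nonzero homology on faces of cardinality $i_0-1$.

Let $I$ be critical. Choose $u\in F$ containing $I\cup\{q\}$ and $v\in F$ containing $I\cup\{p\}$, and put
\[
u'=u-\one_I,\qquad v'=v-\one_I .
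\]
Then $u_p=v_q=0$. By Proposition~\ref{pool}(b),(c), $u$ has level $o(1)$ and $v$ has level $1-o(1)$.

\begin{lem}\label{extreme}
The vectors $u'$ and $v'$ vanish on wide clusters. The vector $u'$ is supported on bottom bases and $v'$ on top bases. Moreover $\bar u'_i\geq|C_i|/4c$ for $i\in S$, and $\bar v'_j\geq C_j/4c$ for $j\in T$.
\end{lem}
\begin{proof}
A cluster has at most $c$ members, so the inequalities follow from Proposition~\ref{pool}(b) when the entry of $C$ is large. When $C_i$ is bounded, $m^k_i=0$ for near $k$, and \eqref{expand} and integrality give $\bar v'_i-\bar u'_i=C_i$. This proves the inequalities.

Work in the bottom frame, and suppose $u'_k>0$ for a near index $k$ which is not a base. Choose $k$ so that its base $\beta$ has $|C_\beta|$ maximal. If $i\in S$ and $m^k_i\neq0$, then $|C_i|>|C_\beta|$, so $u'_i=\bar u'_i$. Also $m^k_i=o(|C_i|)$. Hence $u'-l^k$ is nonnegative and is positive at $q$. By \eqref{pq} it is positive at $p$, so $I$ is not critical, a contradiction. The same argument applies to $v'$.

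Now use the \emph{mixed frame}, with top bases in the clusters meeting $T$ and bottom bases in all others. There $u'_i=\bar u'_i$ on $S$ and $v'_j=\bar v'_j$ on $T$. So $C_i$ is bounded at every light $i\in S\cup T$, and $u'_i\geq|C_i|$ at every light $i\in S$.

Suppose $u'_k>0$ for some $k$ in a wide cluster. Some move starting from $k$ has offset bounded away from the integers. Add a multiple of $C$ to get a vector $l$ whose offset is at a middle level. By \eqref{move}, $l_i$ lies between $0$ and $C_i$ for $i\in S\cup T$. Thus $l_\Lambda$ is bounded, $(u'+l)_\Lambda\geq0$, and $u+l$ has middle level. Lemma~\ref{middle}(b) and Proposition~\ref{pool}(c) show that $I$ is not critical. Finally, $u'$ and $v'$ have the same sum on each wide cluster.
\end{proof}

\begin{lem}\label{match}
There is a critical face $I$ of cardinality $i_0-1$ for which $u'$ and $v'$ have no common single index.
\end{lem}
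\begin{proof}
Let $I$ be critical, and let $I_1$ be obtained by removing its single indices. We claim that $u$ and $v$ are the only elements of $F$ containing $I_1$.

Let $x$ be such an element. Sums on wide clusters are constant, so $x$ agrees with $u$ on them. Hence $h(x-u)$ is an integer, and by the levels it is $0$ or $1$. In particular $h(v-u)=1$. Suppose $h(x-u)=0$. In the bottom frame, $x-u=\sum n_kl^k$ over the near indices which are not bases, and $n_k\geq0$ by Lemma~\ref{extreme}. Each of these $l^k$ is negative at $p$, and $u_p=0$, so $x=u$. Symmetrically, $h(x-u)=1$ gives $x=v$.

It follows that the critical faces with the same $I_1$ are the sets $I_1\cup J$, where $J$ is any set of single indices contained in both $u$ and $v$. Filter the relative chain complex by $|I_1|$. The summand of the associated graded complex belonging to $I_1$ is the augmented chain complex of a simplex. It is acyclic unless $u$ and $v$ have no common single index, in which case it consists of $I_1$ alone. Since there is homology in cardinality $i_0-1$, such a face of that cardinality exists.
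\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
Take $I$ as in Lemma~\ref{match} and use the mixed frame. By \eqref{hyp},
\begin{equation}\label{toobig}
\|v'\|_1=|b|-i_0+1\geq e-c+2 .
\end{equation}
We show that $\|v'\|_1\leq\deg C$ and that $C$ is an empty circuit of the original lattice $\widehat L$. Lemma~\ref{empty} then contradicts \eqref{toobig}.

Let $\Gamma$ run over the narrow clusters with more than one member. Let $\lambda^\Gamma$ be the move from the bottom base of $\Gamma$ to its top base, and $m^\Gamma$ its vector $m$. By Lemma~\ref{extreme} and $h(v'-u')=1$,
\begin{equation}\label{final}
\textstyle v'-u'=C+\sum_\Gamma n_\Gamma\lambda^\Gamma,\qquad n_\Gamma\in\N .
\end{equation}
Let $Y$ consist of $T$ and the top bases of these clusters. By Lemmas~\ref{extreme} and~\ref{match}, $v'$ is supported in $Y$ and $u'$ vanishes on $Y$. The entries of $C$ on $Y$ have sum $\deg C$. Those of $\lambda^\Gamma$ have sum $1+\sum_Tm^\Gamma_j\leq0$, because the offset is negative and $m^\Gamma_p\leq-1$. Summing \eqref{final} over $Y$ gives $\|v'\|_1\leq\deg C$.

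Suppose that a point $a_k$ of the configuration of $\widehat L$, with $k\notin S\cup T$, is a convex combination $\sum_{S\cup T}f_ia_i$. The points are distinct, so $f_i<1$. Since $\deg C>e/2$, Lemma~\ref{deg}(a) shows that the $a_i$, $i\in S\cup T$, generate a saturated subgroup. So $\widehat L$ contains a vector $l=\one_k-f+\phi C$ with $0<\phi<1$, and
\[
l_i=\lfloor\phi C_i\rfloor\ \text{ lies between $0$ and $C_i$ for }i\in S\cup T .
\]

First let $k$ be a coordinate of $L$. Then $k$ is not a base and $l=l^k+tC$ with $t\in\Z$. At the base $\beta$ of $k$ we have $l_\beta=tC_\beta-1$, so $\beta\in S\cup T$. If $\beta\in S$, then $m^k_p<0$, so $l_p\geq0$ forces $t\geq1$, and then $l_\beta<C_\beta$. If $\beta\in T$, then $l_\beta\geq0$ forces $t\geq1$, and $m^k_p>0$ gives $l_p>C_p$. Both are impossible.

So $k$ is one of the deleted coordinates. It suffices to find a nonnegative vector $x\in u'+\widehat L$ with $x_k=1$, since then $x+\one_I\in F$ does not vanish at $k$. If $\phi\to0$, take $x=u'+l$; it is nonnegative because $u'_i\geq\max(1,|C_i|/4c)$ on $S$. If $\phi\to1$, take $x=v'+l-C$. Otherwise we may assume that $\phi$ is at a middle level, and we take
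\[
\textstyle x=u'+l+\sum_\Gamma\lfloor\phi n_\Gamma\rfloor\lambda^\Gamma .
\]
At a coordinate $i\neq k$ where all $m^\Gamma$ vanish, the terms of \eqref{final} have a common sign, so $x_i$ lies between $u'_i$ and $v'_i$. At any other coordinate $i\neq k$ we have $|C_i|\to\infty$ and $x_i=(1-\phi)u'_i+\phi v'_i+o(|C_i|)$, which is positive by Lemma~\ref{extreme}. Thus $C$ is empty, and the proof is complete.
\end{proof}

\begin{cor}
For each $c$, at most finitely many toric ideals of codimension $c$ violate the Eisenbud--Goto inequality, up to permuting variables and adjoining unused ones. Over an algebraically closed field the same holds for homogeneous binomial prime ideals without linear forms, if rescaling of variables is also allowed.
\end{cor}
\begin{proof}
A counterexample has $e<e_0(c)$. Its lattice is the saturation of the span of $c$ circuits, each of degree at most $e$ by Lemma~\ref{deg}(a). This leaves finitely many possibilities. A binomial prime containing no variable becomes toric after rescaling \cite{ES}.
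\end{proof}

\begin{cor}
Let $A\subset\Z^d$ consist of $d+c+1$ points which affinely generate $\Z^d$, with convex hull of normalized volume $e\geq e_0(c)$.
\begin{enumerate}
\item[(a)] Every element of a minimal Markov basis of the homogeneous toric ideal of $A$, and in particular every indispensable binomial, has degree at most $e-c+1$.
\item[(b)] The cardinality of the $N$-fold sumset $A+\cdots+A$ is a polynomial in $N$ for $N\geq e-c$.
\end{enumerate}
\end{cor}
\begin{proof}
The degrees of minimal generators are at most the regularity, which gives (a). The cardinality in (b) is the Hilbert function of $R/I$. This ring has positive depth, so its Hilbert function and Hilbert polynomial agree for $N\geq\reg R/I$, and $\reg R/I\leq e-c$.
\end{proof}

For bounds on the threshold in (b) valid for all $A$, see \cite{GSW}.

\end{document}
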